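# Non-formal Quantization and Integrability of Poisson Manifolds and Lie Algebroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a star product extends from slowly varying functions to waves of length of order $\hbar$. We prove that any such extension forces the Poisson manifold to be integrable by a symplectic groupoid. Conversely, on an integrable Poisson manifold the only remaining obstruction is a Bohr–Sommerfeld condition for the spheres in the source fibres. When it holds, we construct the algebra modulo $O(\hbar^\infty)$. No regularity, polarization or Hausdorff assumption on the groupoid is made. For the dual of a Lie algebroid $E$, non-formal quantizability is equivalent to the integrability of $E$.

## 1 Introduction

Every Poisson manifold carries a formal star product [18]. For the dual $E^*$ of a Lie algebroid, Neumaier and Waldmann [22] obtained such products by a Fedosov construction and recovered the enveloping algebra of $E$ on polynomial functions. This needs no condition on $E$. The analytic quantizations of $E^*$ in [19, 23], in contrast, start from a Lie groupoid integrating $E$, which need not exist [1, 7]. For general Poisson manifolds, Karasev, Weinstein and Zakrzewski proposed to obtain non-formal quantizations from symplectic groupoids [16, 24, 25]. We ask whether the groupoid is necessary, and whether it is sufficient.

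Some care is needed in posing the question, since strict quantizations in the first-order sense always exist [20]. The distinction appears only for functions oscillating at frequency $1/\hbar$.

Fix $I\subseteq(0,1]$ with $0\in\overline I$. All objects are families indexed by $\hbar\in I$ and are taken modulo $O(\hbar^\infty)$. They may depend smoothly on parameters in a *box* $P$, that is, a product of compact intervals. We use two spaces of functions on a Poisson manifold $(M,\pi)$.

- $\mathcal S(P)$ consists of the *slowly varying* functions $f_0+\hbar f_1+\cdots$ with common compact support.
- For open $W\subseteq T^*M$, the space $\mathcal M(P,W)$ consists of the tempered families with compact semiclassical wave front set in $W$. Typical elements are the waves $ae^{i\varphi/\hbar}$ with $d\varphi\in W$.

If $W$ contains the zero section, then $\mathcal S\subset\mathcal M$.

**Definition 1.1 (Asymptotic algebra).** An asymptotic algebra assigns to each box $P$ an associative $\mathbb C[\hbar,\hbar^{-1}]$-algebra $\mathcal A(P)$. It has functorial pull-backs along affine maps, and commuting partial derivatives which are derivations and obey the chain rule. We require that every $y\in\mathcal A(P\times J)$ with $\partial_ty=0$, where $t$ is the coordinate of the interval $J$, be pulled back from $P$.

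Any family of normed algebras $A_\hbar$ gives an example. One takes the smooth maps $P\to A_\hbar$ whose derivatives grow polynomially in $1/\hbar$, modulo those whose derivatives are all $O(\hbar^\infty)$. Systems of seminorms work equally well if the product has polynomial bounds, and associativity is only needed up to $O(\hbar^\infty)$.

**Definition 1.2 (Non-formal quantization).** A non-formal quantization of $(M,\pi)$ over $I$ consists of an asymptotic algebra $\mathcal A$, an open neighbourhood $W$ of the zero section, and $\mathbb C[\hbar,\hbar^{-1}]$-linear maps $Q:\mathcal M(P,W)\to\mathcal A(P)$ commuting with pull-backs and derivatives, such that:

1. $Q$ is injective.
2. There is a differential star product $\star$ for $\pi$ with $Q(f)Q(g)=Q(f\star g)$ for $f,g\in\mathcal S$.
3. For $f\in\mathcal S$ there are semiclassical pseudodifferential operators $L_f,R_f$ over $W$ with $Q(f)Q(u)=Q(L_fu)$ and $Q(u)Q(f)=Q(R_fu)$.

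The last condition says that multiplying a wave by a slowly varying function does not change its wave vector. It holds for the Weyl–Moyal product. More generally, suppose that a tempered product sends $e^{ipx/\hbar}$ and $e^{iqx/\hbar}$, for small $p,q$, to $a\,e^{iS(p,q,x)/\hbar}$, with a classical amplitude $a$ and a real phase satisfying $S(p,0,x)=S(0,p,x)=px$. Fourier decomposition of $f$ and stationary phase then give condition 3. The definition itself assumes no integral formula, no positivity, and nothing about the form of a product of two waves.

The operators $L,R$ form a *quantum realization*, a notion which involves only a neighbourhood of the zero section. It has *periods*, which are associated with spheres in the source fibres. Both are defined in Section 3. Our main results are as follows.

**Theorem 1.3.** *Let $(M,\pi)$ be a Poisson manifold.*

1. *It has a non-formal quantization over $I$ if and only if it is integrable and has a quantum realization with trivial periods over $I$. The quantization can be chosen to induce that realization near the zero section.*
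2. *If $M$ is integrable, every star product is equivalent to one with a quantum realization. The periods are automatically trivial if the source fibres of the source-simply connected groupoid have $\pi_2=0$.*
3. *Suppose that $M$ has a non-formal quantization over $I$, and let $\theta$ be the symplectic area of a sphere in a source fibre. Then $e^{i\theta/\hbar}$ converges as $\hbar\to0$ in $I$. In particular, $\theta=0$ if $I=(0,1]$.*

**Theorem 1.4.** *The dual of a Lie algebroid $E$ has a non-formal quantization if and only if $E$ is integrable. In that case there is one over $(0,1]$ given by an exactly associative normed algebra.*

The algebra constructed for Theorem 1.3 is an algebra modulo $O(\hbar^\infty)$. We do not claim that it comes from $C^*$-algebras.

The idea of representing left and right multiplication by operators on a symplectic realization is due to Karasev. Gluing wave packets under a Bohr–Sommerfeld condition goes back to Karasev and Maslov [17]; see also Fedosov [12] for the symplectic case. Hawkins [15] quantizes groupoids that have a suitable polarization. Fourier integral operators associated with local symplectic groupoids are studied in [5], and their leading symbols in [4].

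The relation of non-formal products to integrability has been taken up by Cabrera and Fernandes [3] in the setting of Fourier integral operators. A further paper of theirs is listed in [4] as in preparation. We know of no published proof of the necessity of integrability. Our proof is modelled on two classical statements: complete symplectic realizations force integrability [8], and integrability is tied to the associativity of a local groupoid [13]. The existence part of Theorem 1.4 is essentially contained in [19, 23].

Section 2 collects the microlocal and geometric tools. Section 3 introduces quantum realizations and their periods. Section 4 proves that integrability is necessary, and Section 5 constructs the algebra. Section 6 treats Lie algebroids and gives examples.

## 2 Preliminaries on microfunctions and Hamiltonian paths

Our conventions are $[f,g]_\star=i\hbar\{f,g\}+O(\hbar^2)$ and $X_f=\{\cdot,f\}$, both on $M$ and on $T^*M$. We suppress the box $P$ when it plays no role.

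### 2.1 Microfunctions

An element of $\mathcal M(P,W)$ is represented by smooth functions $u_\hbar$ on $P\times M$ with common compact support. Each derivative grows at most polynomially in $1/\hbar$. Moreover, $u=Xu+O(\hbar^\infty)$ for a compactly microlocalized operator $X$, and $\mathrm{WF}(u)\subset P\times W$.

Let $\Psi(W)$ be the algebra of classical semiclassical pseudodifferential operators of order zero over $W$, modulo $O(\hbar^\infty)$. A full symbol calculus identifies it with $C^\infty(W)[[\hbar]]$, endowed with a differential star product. It acts on $C^\infty(M)[[\hbar]]$ by formal differential operators when $W$ contains the zero section.

We use the following standard facts, all valid with parameters. See [26] for (a), (b), (d) and [6] for (c).

**(a)** $\mathcal M(P,W)$ is the space of compactly supported sections of a sheaf $\mathcal M$ on $P\times W$, and the support of a section is its wave front set. The algebra $\Psi(W)$ acts locally and faithfully, and provides cut-offs.

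**(b)** Let $A(t)\in\Psi(W)$ have real principal symbol. The equation $i\hbar\partial_tu=Au+v$ has at most one solution with a given initial value. It has one as long as the Hamiltonian trajectories issuing from the wave front sets of the data stay in $W$. For $v=0$ the solution operator is invertible and moves wave front sets by the flow. It therefore gives isomorphisms of stalks along each trajectory in $W$.

**(c)** Take coordinates centred at $x$. For a Gaussian $\phi$, let $\phi^\hbar(y)=\hbar^{-d/4}\phi(y/\sqrt\hbar)$, suitably cut off. Its wave front set is $\{(x,0)\}$. Suppose that the principal symbols $a_t$ in (b) are all critical at $(x,0)$. Then the solution with initial value $\phi^\hbar$ and $v=0$ is, at time one,
$$
\exp\Big(-\frac i\hbar\int_0^1a_t(x,0)\,dt\Big)\,\phi_1^\hbar+O_{L^2}(\sqrt\hbar),
$$
where $\phi_1$ is a non-zero Gaussian independent of $\hbar$.

**(d)** An operator $c\mapsto\int c(q)\,b(q,y;\hbar)\,e^{iS(q,y)/\hbar}dq$ with real phase $S$ is microlocally invertible wherever $b$ is elliptic and $\det\partial_q\partial_yS\ne0$.

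### 2.2 Words and variations

Fix a star product. A *Hamiltonian path* is a smooth map $F:[0,1]\to\mathcal S$ whose leading term $f$ is real. A *word* is a finite sequence of paths, viewed as one piecewise smooth path. We write $F'F$ for $F$ followed by $F'$. The inverse word $\bar F$ is obtained by reversing time and sign.

Solving $i\hbar\partial_tY=[F,Y]_\star$ defines an automorphism $\mathrm{Ad}_F$ of $\mathcal S$. At each order in $\hbar$ this is a transport equation along the flow of $f$, so it has a unique solution.

A *family* $F(\varepsilon)$, $\varepsilon\in[0,1]$, is a word of fixed length depending piecewise smoothly on $\varepsilon$. In the same way we solve
$$
\partial_tG=\partial_\varepsilon F+\frac1{i\hbar}[F,G]_\star,\qquad G|_{t=0}=0. \tag{2.1}
$$
Equivalently, $i\hbar\partial_t-F$ and $i\hbar\partial_\varepsilon-G$ commute. The value of $G$ at the final time, as a function of $\varepsilon$, is again a word. We call it the *variation* of the family and denote it by $G$ as well.

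**Lemma 2.1.**

1. *$\mathrm{Ad}_{F(1)}=\mathrm{Ad}_G\,\mathrm{Ad}_{F(0)}$.*
2. *For fixed words $K,K'$, the family $K'F(\varepsilon)K$ has variation $\mathrm{Ad}_{K'}G$. The family $\bar F(\varepsilon)F(\varepsilon)$ has variation zero.*
3. *Suppose $F(\lambda,0)=F(\lambda,1)=0$, and let $G(\lambda)$ be the variation of $\varepsilon\mapsto F(\lambda,\varepsilon)$. Then the family $\lambda\mapsto G(\lambda)$ has variation zero.*

*Proof.* Part 1 follows because the two operators commute. The first claim of part 2 is immediate from (2.1). For the second, the solution along $\bar F$ retraces the solution along $F$.

For part 3, let $G'$ solve (2.1) with $\lambda$ in place of $\varepsilon$, and put
$$
C=i\hbar(\partial_\lambda G-\partial_\varepsilon G')+[G,G']_\star .
$$
The Jacobi identity gives $i\hbar\partial_tC=[F,C]_\star$, and $C=0$ at $t=0$. Hence $C=0$. At the final time this says that $G'$ solves (2.1) for the family $\lambda\mapsto G(\lambda)$, with $\varepsilon$ as time. Finally, $G'$ vanishes for $\varepsilon=0,1$. ∎

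### 2.3 Integrability

Give $T^*M$ the anchor $df\mapsto X_f$ and the bracket $[df,dg]=-d\{f,g\}$. We use the following form of the Crainic–Fernandes criterion.

**Proposition 2.2.** *If $M$ is not integrable, there are points $y_n\to x$ and non-zero covectors $v_n\in T^*_{y_n}M$ with $v_n\to0$ and the following property. For each real $f\in C_c^\infty(M)$ with $df(y_n)=v_n$, there is a family from $0$ to the constant path $f$ whose variation has leading term critical at $y_n$ for every $\varepsilon$.*

*Proof.* By [7, Theorem 4.1], there are such $v_n$ for which the constant cotangent path $v_n$ is homotopic to the zero path. Let $a(\varepsilon,t)$ be a smooth homotopy with base map $\gamma$. Choose compactly supported functions $f(\varepsilon,t)$ with differential $a(\varepsilon,t)$ at $\gamma(\varepsilon,t)$, with $f(0,t)=0$ and $f(1,t)=f$.

The differential of the leading part of (2.1) is the equation $\partial_t\eta-\partial_\varepsilon\xi=[\eta,\xi]$ for $\xi=df$ and $\eta=dg$. By [7, Proposition 1.3], being a homotopy means that $\eta(\varepsilon,1)$ vanishes at $y_n$. ∎

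If $M$ is integrable, let $\Sigma$ be its source-simply connected symplectic groupoid [8, 9]. Write $\alpha$ for the target, which is a Poisson map, and $\beta$ for the source. The manifold $\Sigma$ may be non-Hausdorff, but the fibres of $\alpha$ and $\beta$ are Hausdorff. They are symplectically orthogonal to each other.

The fields $X_{f\circ\alpha}$, for $f\in C_c^\infty(M)$, are complete and span the tangent spaces of the $\beta$-fibres. A word $F$ thus defines a symplectomorphism $\Lambda_F$ of $\Sigma$. For a family, $\varepsilon\mapsto\Lambda_{F(\varepsilon)}\rho$ is a trajectory of the variation. The same statements hold with $\alpha$ and $\beta$ exchanged.

**Remark 2.3.** The value of $X_{f\circ\alpha}$ at $\sigma$ depends only on $df$ at $\alpha(\sigma)$. Hence any family of paths in a $\beta$-fibre consists of trajectories of a family of words. The words can be chosen to be zero on constant paths. Two words of equal length with the same trajectory from $\rho$ are joined by linear interpolation, without changing that trajectory.

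## 3 Quantum realizations and their periods

**Definition 3.1.** A *quantum realization* of a star product $\star$ consists of an open neighbourhood $W$ of the zero section, a homomorphism $L:\mathcal S\to\Psi(W)$ and an antihomomorphism $R:\mathcal S\to\Psi(W)$. They are $\mathbb C[\hbar]$-linear, are compatible with pull-backs and derivatives, and satisfy
$$
[L_f,R_g]=0,\qquad L_fg=f\star g=R_gf\qquad(f,g\in\mathcal S).
$$

Every non-formal quantization gives a quantum realization, by associativity, the injectivity of $Q$ and (a).

**Lemma 3.2.** *After shrinking $W$, the principal symbols of $L_f$ and $R_f$ are $f_0\circ\alpha$ and $f_0\circ\beta$ for smooth retractions $\alpha,\beta:W\to M$, and $\alpha$ is Poisson. If $M$ is integrable, $W$ can be shrunk and identified symplectically with a neighbourhood of the units in $\Sigma$. This can be done so that $\alpha,\beta$ become target and source and $\beta:W\to M$ is a tubular neighbourhood.*

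*Proof.* Evaluating the principal symbol of $L_f$ at a point gives a character of $C_c^\infty(M)$. This is either zero or a point evaluation. At $(x,0)$ it is evaluation at $x$, because $L_fg=fg+O(\hbar)$. So $\alpha$ is defined on an open neighbourhood of the zero section. It is smooth since all $f\circ\alpha$ are smooth, and it is Poisson since $L$ preserves commutators. The same argument gives $\beta$, which is constant along the fields $X_{f\circ\alpha}$.

The last statement follows from the uniqueness of the germ of a symplectic realization with a Lagrangian section [10]. ∎

From now on $W$ is always shrunk so that $\alpha$ and $\beta$ are defined. In particular, the principal symbols of $L_f$ and $R_f$ are real when $f_0$ is real.

For a word $F$, let $S_F$ be the solution operator of $i\hbar\partial_tu=L_Fu$. By (b) it is defined on the stalk at $\rho$ whenever the trajectory of $\rho$ stays in $W$. It satisfies
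$$
S_FL_g=L_{\mathrm{Ad}_Fg}S_F,\qquad S_FR_g=R_gS_F. \tag{3.1}
$$

**Definition 3.3 (Periods).** Let $F(\varepsilon)$ be a family with $F(0)=F(1)=0$ and variation $G$. Let $\rho\in W$ be a point whose trajectory under $G$ stays in $W$. The operator $S_G$ on the stalk at $\rho$ is a *period*. The periods are *trivial* if all of them are the identity, with arbitrary parameters.

Triviality persists when $W$ is shrunk. We now prove Theorem 1.3(2).

**Proposition 3.4.** *Let $M$ be integrable. Every differential star product is equivalent to one with a quantum realization.*

*Proof.* Identify a tubular neighbourhood $\beta:W\to M$ of the units in $\Sigma$ symplectically with a neighbourhood of the zero section of $T^*M$. Through $f\mapsto X_{f\circ\alpha}$, skew multiderivations $C^\infty(M)^k\to C^\infty(W)$ along $\alpha$ correspond to $k$-forms along the $\beta$-fibres. The Chevalley–Eilenberg differential becomes the fibrewise de Rham differential, up to sign. Its cohomology vanishes in positive degrees.

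We construct $L=\alpha^*+\hbar D_1+\cdots$, with differential operators $D_j$ along $\alpha$, by the usual obstruction calculus; compare [2]. Suppose that
$$
L_{f\star g}-L_fL_g=\hbar^{k+1}B(f,g)+\cdots .
$$
Associativity makes $B$ a Hochschild cocycle, so its skew part $B^-$ is a biderivation.

For $k=0$ we have $B^-=0$, since $\alpha$ is Poisson. For $k\ge1$ the Jacobi identity shows that $B^-$ is closed. Adding $\hbar^k\vartheta$ to $L$, for a derivation $\vartheta$, preserves multiplicativity modulo $\hbar^{k+1}$. It changes $B^-$ by a non-zero constant multiple of $d\vartheta$. So we may assume $B^-=0$.

The differential Hochschild complex of $C^\infty(M)$ is a complex of vector bundle maps, filtered by order, with cohomology $\Lambda^\bullet TM$ [14]. It splits, so this description survives pull-back by $\alpha$. Hence $B$ is a coboundary, which we remove by choosing $D_{k+1}$. The induction converges $\hbar$-adically.

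The map $f\mapsto L_f1$ is a series of differential operators starting with the identity. Use it to replace $\star$ by an equivalent product. Then $L_f1=f$, and therefore $L_fg=L_fL_g1=f\star g$.

Given $g$, we next construct an operator $r=\beta^*g_0+\hbar r_1+\cdots$ which commutes with all $L_f$ and satisfies $r1=g$. Suppose that
$$
(i\hbar)^{-1}[L_f,r]=\hbar^k\vartheta(f)+\cdots,\qquad k\ge1 .
$$
The Leibniz rule and the Jacobi identity show that $\vartheta$ is a closed fibrewise one-form. It is removed by a unique $r_k$ with prescribed restriction to $M$. Choose that restriction so that $r1=g$ holds through order $k$.

Thus $R_g=r$ exists, is unique, and depends smoothly on parameters. We have $R_gf=R_gL_f1=L_fg$. Uniqueness gives $R_gR_{g'}=R_{g'\star g}$. ∎

**Proposition 3.5.** *Let $M$ be integrable and $W\subseteq\Sigma$ as in Lemma 3.2. If the $\beta$-fibres have $\pi_2=0$, the periods are trivial.*

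*Proof.* Take $F(\varepsilon)$ and $\rho$ as in Definition 3.3, and put $x=\beta(\rho)$. The trajectories of $\rho$ form a square in $\beta^{-1}(x)$. Three of its sides are constant, and the fourth lies in the contractible set $W\cap\beta^{-1}(x)$. Since $\pi_2=0$, it deforms through such squares to the constant square.

By Remark 2.3, this deformation is induced by words $F(\lambda,\varepsilon)$ with
$$
F(1,\varepsilon)=F(\varepsilon),\qquad F(0,\varepsilon)=F(\lambda,0)=F(\lambda,1)=0 .
$$
Let $G$ and $G'$ be as in the proof of Lemma 2.1(3), evaluated at the final time. Solve $i\hbar\partial_\varepsilon u=L_Gu$ with an initial value independent of $\lambda$ and microlocalized sufficiently close to $\rho$. All the trajectories involved stay in $W$.

The function $i\hbar\partial_\lambda u-L_{G'}u$ solves the same equation with initial value zero, so it vanishes. At $\varepsilon=1$ we have $G'=0$. Hence $S_{G(\lambda)}$ is independent of $\lambda$, and it is the identity for $\lambda=0$. ∎

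## 4 The necessity of integrability

Fix a non-formal quantization, and let $\mathcal A^+$ be $\mathcal A$ with a unit adjoined. The key point is that associativity lets us solve evolution equations for all times, although we control the algebra only near the zero section.

**Lemma 4.1.** *Let $F\in\mathcal S(P\times[0,1])$ have real leading term. There is a finite subdivision of $[0,1]$ on which*
$$
i\hbar\partial_ty=Q(F)y \tag{4.1}
$$
*has a unique piecewise solution in $\mathcal A^+$, matching at the subdivision points, for each initial value.*

*Proof.* The wave front set of $F$ is a compact subset of the zero section. Choose $\delta>0$ so that the flows of $f\circ\alpha$ and $f\circ\beta$ keep it in $W$ for time $\delta$ in either direction, from any initial time.

Let $J$ be an interval of length at most $\delta$. By (b) we can solve, for $(t,s)\in J\times J$,
$$
i\hbar\partial_tw=L_{F(t)}w+F(t),\qquad i\hbar\partial_tw'=-R_{F(t)}w'-F(t),
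$$
with $w=w'=0$ at $t=s$. Put $U=1+Q(w)$ and $V=1+Q(w')$. Then
$$
i\hbar\partial_tU=Q(F)U,\qquad i\hbar\partial_tV=-VQ(F),\qquad U|_{t=s}=V|_{t=s}=1 .
$$

If $t_0$ is the left end point of $J$, then $U(t,t_0)y(t_0)$ is a solution on $J$. Conversely, for any solution $y$, associativity gives $\partial_t\big(V(t,s)y(t)\big)=0$. Comparing $t=s$ with $t=t_0$ yields $y(s)=V(t_0,s)y(t_0)$. This proves uniqueness on $J$, and we continue over finitely many intervals. ∎

For a word $F$, let $U_F\in\mathcal A^+$ be the final value of the solution starting at $1$.

**Lemma 4.2.**

1. *If the family $F(\varepsilon)$ has variation $G$, then $U_{F(1)}=U_GU_{F(0)}$.*
2. *If the trajectories of $\mathrm{WF}(u)$ under $F$ stay in $W$, then $U_FQ(u)=Q(S_Fu)$.*

*Proof.* Let $U(\varepsilon,t)$ solve (4.1) with initial value $1$. By (2.1) and Definition 1.2(2), the operators $i\hbar\partial_t-Q(F)$ and $i\hbar\partial_\varepsilon-Q(G)$ commute. Thus $i\hbar\partial_\varepsilon U-Q(G)U$ solves (4.1) with initial value zero, and so it vanishes. At the final time this gives
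$$
i\hbar\partial_\varepsilon U_{F(\varepsilon)}=Q(G)U_{F(\varepsilon)},
$$
and uniqueness proves part 1. In part 2, both sides are final values of solutions of (4.1) starting at $Q(u)$. ∎

**Proposition 4.3.** *$M$ is integrable, and the periods of the associated realization are trivial.*

*Proof.* Suppose that $M$ is not integrable, and take $x,y_n,v_n$ from Proposition 2.2. Choose functions $x^1,\dots,x^d\in C_c^\infty(M)$ which are coordinates near $x$, and put $f_v=\sum v_jx^j$.

Let $\Phi^v$ be the flow of $f_v\circ\alpha$. For $(y,v)$ near $(x,0)$, the trajectory of $(y,0)$ stays in $W$ up to time one. The fields $X_{x^j\circ\alpha}$ are linearly independent at $(x,0)$, since $\alpha$ is a submersion there. Consequently
$$
\Phi^v_1(y,0)\ne(y,0)\quad\text{for all }(y,v)\text{ near }(x,0)\text{ with }v\ne0. \tag{4.2}
$$

Fix a large $n$ and write $y=y_n$ and $v=v_n$. There is a family from $0$ to $f_v$ whose variation $G$ has leading term $g$ critical at $y$. Lemma 4.2(1) gives $U_{f_v}=U_G$. The flow of $g\circ\alpha$ fixes $(y,0)$.

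Take $u$ with $\mathrm{WF}(u)=\{(y,0)\}$. Lemma 4.2(2) applies to both $f_v$ and $G$, and gives
$$
Q(S_{f_v}u)=U_{f_v}Q(u)=U_GQ(u)=Q(S_Gu).
$$
By injectivity, $S_{f_v}u=S_Gu$. But the two wave front sets are $\{\Phi^v_1(y,0)\}$ and $\{(y,0)\}$, contradicting (4.2).

Finally, if $F(0)=F(1)=0$, then $U_G=1$. Hence $Q(S_Gu)=Q(u)$ for every $u$ microlocalized near a point whose trajectory stays in $W$. So every period is the identity. ∎

*Proof of Theorem 1.3(3).* Let $\gamma(\varepsilon,t)$ be a sphere in $\beta^{-1}(x)$. We may take it to be based at the unit, since the fibre is connected.

By Remark 2.3, it is the family of trajectories of real Hamiltonians $f(\varepsilon,t)$ with $f(0,\cdot)=f(1,\cdot)=0$. We choose them to vanish at $c=\alpha\circ\gamma$. Let $g(\varepsilon,t)$ be the leading term of the solution of (2.1). Then $\partial_tc=X_f$ and $\partial_\varepsilon c=X_g$, and $g(\varepsilon,1)$ is critical at $x$.

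Differentiating $f(c)=0$ in $\varepsilon$ gives $\partial_\varepsilon f=-\{f,g\}$ along $c$. Equation (2.1) gives $\frac d{dt}g(c)=\partial_\varepsilon f$. Therefore
$$
\int_0^1g(\varepsilon,1)(x)\,d\varepsilon=-\iint\{f,g\}(c)\,dt\,d\varepsilon=\pm\theta .
$$

The period at $(x,0)$ is trivial, so (c) yields $e^{\mp i\theta/\hbar}\phi_1\to\phi$ in $L^2$. Hence $e^{i\theta/\hbar}$ converges. ∎

## 5 The construction on the symplectic groupoid

Now let $M$ be integrable, and fix a quantum realization with trivial periods. Take $W\subseteq\Sigma$ as in Lemma 3.2. We glue copies of $\mathcal M$ to a sheaf on $\Sigma$, and then show that its compactly supported sections form an algebra.

### 5.1 Gluing

Call a family *admissible at* $\rho$ if $\Lambda_{F(\varepsilon)}\rho\in W$ for all $\varepsilon$. This curve is the trajectory of the variation $G$, so $S_G$ is defined along it.

**Lemma 5.1.** *For each word $F$ and each $\rho\in W$ with $\Lambda_F\rho\in W$, there is an isomorphism of stalks $T_F:\mathcal M_\rho\to\mathcal M_{\Lambda_F\rho}$ with the following properties.*

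1. *Near $\rho$, it is induced by a single solution operator as in (b).*
2. *$T_FL_g=L_{\mathrm{Ad}_Fg}T_F$ and $T_FR_g=R_gT_F$.*
3. *$T_0=\mathrm{id}$, and $T_{F'F}=T_{F'}T_F$ whenever the right-hand side is defined. Cancelling a subword $\bar KK$ does not change $T_F$.*

*Proof.* The $\beta$-fibre through $\rho$ is simply connected and meets $W$ in a connected set. So the trajectory of $\rho$ under $F$ can be contracted to the constant path, keeping its initial point fixed and its end point in $W$. By Remark 2.3 there is an admissible family from the zero word to $F$. Put $T_F=S_G$, where $G$ is its variation.

Two such families combine to a family from $0$ to $0$. Triviality of the periods therefore makes $T_F$ independent of the choice. The same family is admissible at all nearby points, which proves part 1. Part 2 follows from (3.1) and Lemma 2.1(1).

For the product formula, first deform $0\,0$ to $0\,F$, and then $0\,F$ to $F'F$. The variations are those of the families defining $T_F$ and $T_{F'}$.

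By Lemma 2.1(2), a subword $\bar KK$ can be deformed to zero with vanishing variation. Inserting or deleting zero paths changes no variation. ∎

The charts $\Lambda_K:W\to\Sigma$, for all words $K$, cover $\Sigma$. By Lemma 5.1 the transition maps $T_{\bar K'K}$ satisfy the cocycle condition. They glue the copies of $\mathcal M$ to a sheaf $\mathcal H$ on $P\times\Sigma$.

In the chart $K$, let $f\in\mathcal S$ act by $L_{\mathrm{Ad}_K^{-1}f}$ and by $R_f$. By Lemma 5.1(2) these formulas define global commuting operators on $\mathcal H$, again denoted by $L_f$ and $R_f$. Their principal symbols are $f_0\circ\alpha$ and $f_0\circ\beta$.

We define compactly supported sections as is usual on non-Hausdorff manifolds [11]. Take the sections of $\mathcal H$ with compact support in a Hausdorff open set, and extend them by zero. Let $\mathcal A(P)$ be their span inside the product of all stalks. By microlocal cut-offs, every element of $\mathcal A(P)$ is a finite sum of sections supported in single charts. The chart of the zero word gives an injection
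$$
Q:\mathcal M(P,W)\longrightarrow\mathcal A(P).
$$

The transition maps do not depend on parameters. Hence pull-backs, derivatives and multiplication by tempered scalar functions of the parameters are defined on $\mathcal A$.

So are integrals over parameters, which we compute chart by chart. To see that they are well defined, fix $\sigma\in\Sigma$ and consider only the summands whose charts contain $\sigma$. Their sum is a genuine section near $P\times\{\sigma\}$. If its germs all vanish, then by compactness so do those of its integral. In particular $h-h|_{t=0}=\int_0^t\partial_th$, which gives the last requirement of Definition 1.1.

### 5.2 Propagators

**Lemma 5.2.** *Let $F\in\mathcal S(P\times[0,1])$ have real leading term. Each of the equations*
$$
i\hbar\partial_th=L_Fh,\qquad i\hbar\partial_th=R_Fh
$$
*has a unique solution in $\mathcal A(P\times[0,1])$ with a given initial value.*

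*Proof.* We treat $L$; the proof for $R$ is identical. The flow of the principal symbol is complete, so it defines a diffeomorphism $\Phi$ of $P\times[0,1]\times\Sigma$.

Cover a trajectory by finitely many charts and compose the solution operators of (b) in them. The result does not depend on the choices, since the transition maps intertwine the generators. We obtain an automorphism of the sheaf $\mathcal H$ covering $\Phi$. It is the identity at $t=0$, and it conjugates $i\hbar\partial_t$ into $i\hbar\partial_t-L_F$.

A sheaf automorphism covering a diffeomorphism preserves $\mathcal A(P\times[0,1])$. The equation is thus reduced to $\partial_th=0$. ∎

Denote the resulting invertible time-one operators by $U^L_F$ and $U^R_F$. A *left operator* is a map
$$
h\longmapsto\int c(p,q)\,U^L_{F(q)}h\;dq ,
$$
where $p\in P$, the variable $q$ ranges over an auxiliary box, $F(q)$ is a word and $c$ is a tempered scalar function. *Right operators* are defined in the same way with $U^R$.

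By the uniqueness in Lemma 5.2, left operators commute with all $R_f$ and with all right operators. Likewise, right operators commute with all $L_f$. We regard $\mathcal S$ as a subspace of $\mathcal A$ through $Q$.

**Lemma 5.3.** *Every $a\in\mathcal A(P)$ is a finite sum $\sum_jT_j\chi_j$, with left operators $T_j$ and $\chi_j\in\mathcal S$. It is also such a sum with right operators.*

*Proof.* First let $a$ be supported in a small neighbourhood of a unit $x$. Take $f_q=\sum q_jx^j$ as in Section 4, and $\chi\in C_c^\infty(M)$ with $\chi(x)\neq0$. For small $q$ the WKB method gives
$$
U^L_{f_q}\chi=b(q,y;\hbar)\,e^{iS(q,y)/\hbar},\qquad S(q,y)=-q\cdot y+O(|q|^2)\ \text{ for } y \text{ near } x,
$$
with $b$ elliptic at $(0,x)$. By (d), every $a$ supported sufficiently near $x$ has the form $\int c\,U^L_{f_q}\chi\,dq$.

An arbitrary point of $\Sigma$ is moved to a unit by some $\Lambda_K$, because the $\beta$-fibres are connected. So $U^L_K$ reduces sections with small support to the previous case. Cut-offs then give the general case.

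For right operators, use the connectedness of the $\alpha$-fibres. ∎

### 5.3 The product

Write $a=\sum_jT_j\chi_j$ with left operators and $h=\sum_kT'_k\chi'_k$ with right operators. The commutation relations give
$$
\sum_jT_jL_{\chi_j}h=\sum_{j,k}T_jT'_k(\chi_j\star\chi'_k)=\sum_kT'_kR_{\chi'_k}a. \tag{5.1}
$$
Define $a\cdot h$ to be this common value. The first expression does not involve the decomposition of $h$, and the last does not involve that of $a$. Hence the product is well defined and bilinear. It is compatible with pull-backs.

By the first expression, multiplication from the left is built from left operators and operators $L_\chi$. By the last, multiplication from the right is built from right operators and operators $R_\chi$. These two kinds of operators commute, which is associativity.

For the Leibniz rule, let $a$ depend on $p$ and $h$ on an independent parameter $p'$. The last expression in (5.1) gives $\partial_p(a\cdot h)=(\partial_pa)\cdot h$. The first gives $\partial_{p'}(a\cdot h)=a\cdot\partial_{p'}h$. Now restrict to $p=p'$.

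Thus $\mathcal A$ is an asymptotic algebra. Taking a single term with the identity operator in (5.1), we find
$$
Q(f)\cdot h=L_fh,\qquad h\cdot Q(f)=R_fh\qquad(f\in\mathcal S).
$$
These are conditions 2 and 3 of Definition 1.2, and $Q$ is injective by construction. Together with Proposition 4.3, this proves Theorem 1.3(1). ∎

## 6 Lie algebroids and examples

*Proof of Theorem 1.4.* Let $E\to X$ be a Lie algebroid of rank $N$. If $E^*$ has a non-formal quantization, its cotangent Lie algebroid is integrable by Theorem 1.3. The conormal bundle of the zero section of $E^*$ is a Lie subalgebroid isomorphic to $E$. Hence $E$ is integrable [21].

Conversely, let $\mathcal G$ integrate $E$, and choose a smooth Haar system. Take $A_\hbar=C_c^\infty(\mathcal G)$ with convolution. Its norm is the supremum of the $L^1$-norms over source and target fibres. Identify a neighbourhood $O$ of the zero section of $E$ with a neighbourhood of the units, so that the source map is the bundle projection. Following [19], put
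$$
Q(u)(x,v)=\kappa(x,v)\,(2\pi\hbar)^{-N}\int_{E_x^*}e^{i\langle\xi,v\rangle/\hbar}u(x,\xi)\,d\xi .
$$
Here $\kappa$ is a cut-off supported in $O$ and equal to one on a smaller neighbourhood $O'$, and $d\xi$ is dual to the Haar density.

The fibrewise Fourier transform preserves microfunctions and pseudodifferential operators. It induces the canonical symplectomorphism $T^*E^*\cong T^*E$. Let $W$ correspond to $T^*O'$. Then $Q$ is injective on $\mathcal M(W)$, since the $L^1$-norm and the $C^k$-norms of a compactly microlocalized family are equivalent up to powers of $\hbar$ and $O(\hbar^\infty)$.

For $f\in\mathcal S$, the function $Q(f)$ is $O(\hbar^\infty)$ away from the units. Consider arrows $(x,v)$ and $(x,w)$ with $w$ near $v$. The fibre coordinate of $(x,v)(x,w)^{-1}$ is $\Theta(x,v,w)(v-w)$, where $\Theta$ is an invertible matrix. After the substitution $\xi\mapsto\Theta^T\xi$, left convolution with $Q(f)$ is a classical semiclassical pseudodifferential operator along the source fibres. Right convolution is one along the target fibres. This is condition 3.

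On slowly varying functions, stationary phase gives a differential star product. Its bracket is the linear Poisson bracket of $E^*$ [19, 23], for the appropriate sign in the Fourier transform. This is condition 2. ∎

**Corollary 6.1.**

1. *Suppose that all symplectic leaves of $M$ have $\pi_2=0$. Then every star product on $M$ is equivalent to the expansion of a non-formal quantization over $(0,1]$.*
2. *A connected Poisson surface has a non-formal quantization over $(0,1]$ if and only if it is not a symplectic sphere.*
3. *The cubic Poisson structure $\{x_i,x_j\}=(1+|x|^2)\,\epsilon_{ijk}x_k$ on $\mathbb R^3$ has no non-formal quantization over any $I$.*
4. *Let $\omega_1,\omega_2$ be the pull-backs of an area form from the two factors of $S^2\times S^2$. Let $E$ be the central extension of $T(S^2\times S^2)$ by $\omega_1+\sqrt2\,\omega_2$. Then $E^*$ has no non-formal quantization over any $I$.*

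*Proof.* In case 1 the monodromy groups vanish, so $M$ is integrable [7]. A source fibre is a principal bundle over a leaf, and Lie groups have $\pi_2=0$. Hence the source fibres have $\pi_2=0$, and Theorem 1.3 applies.

A leaf of a connected surface has $\pi_2\neq0$ only if it is the whole surface and is a sphere. That case is excluded by Theorem 1.3(3), which proves 2.

In 3, the leaf of radius $r$ has area $4\pi r/(1+r^2)$, and the derivative of this function generates the monodromy [8]. The derivative is non-zero for $r\neq1$ and tends to zero as $r\to1$. So the structure is not integrable.

The algebroid in 4 is the non-integrable example of Almeida and Molino [1]. ∎

In the last example, the star products of [22] exist and converge on all polynomial functions. Nevertheless, no star product on $E^*$ extends to short waves in the sense of Definition 1.2.
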